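\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\begin{center}
{\Large From Kuramoto--Sivashinsky to Navier--Stokes:\\
chaos in Kolmogorov's flow}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that the Navier--Stokes equations with Kolmogorov's steady force
$(R\sin y,0)$ are chaotic. The topological entropy is positive on every
sufficiently large square torus fitting the force if $\sqrt2<R\le2$, and on
every sufficiently large cube if $R>\sqrt2$. The proof shows that long waves
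in a particular oblique direction obey the odd periodic Kuramoto--Sivashinsky
equation, and lifts a known horseshoe through this singular limit. We also
find tori on which the flow has a Lorenz attractor, at Reynolds numbers
arbitrarily close to the instability threshold $\sqrt2$.
\end{abstract}

\section{Introduction}

Zgliczy\'nski and Mischaikow \cite{ZM} developed self-consistent bounds in
order to prove statements about the dynamics of a prescribed dissipative PDE.
They treated equilibria of the Kuramoto--Sivashinsky equation
\begin{equation}\label{eq:KS}
u_t=-\nu u_{xxxx}-u_{xx}+(u^2)_x,\qquad u(t,x)=u(t,x+2\pi)=-u(t,-x),
\end{equation}
and named chaos as a further goal. For (\ref{eq:KS}) this goal was reached by
Wilczak and Zgliczy\'nski \cite{WZ1,WZ2}. Here we reach it for the
Navier--Stokes equations
\begin{equation}\label{eq:NS}
v_t+(v\cdot\nabla)v=\Delta v-\nabla P+R\sin y\;e_1,\qquad
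\operatorname{div}v=0,\qquad \int v=0,
\end{equation}
where $e_1$ is the unit vector in the $x$ direction. Kolmogorov proposed
this problem as a model for the onset of turbulence \cite{AM}. The laminar
solution $v=R\sin y\;e_1$ becomes unstable to long waves at Reynolds number
$R=\sqrt2$ \cite{MS}. Our basic result is the following.

\begin{thm}\label{thm:2d}
Let $\sqrt2<R\le2$. For all sufficiently large integers $N$, equation
(\ref{eq:NS}) on $\R^2/2\pi N\Z^2$ has positive topological entropy on its
global attractor. The same holds on the torus with periods $(2\pi/k,0)$ and
$(-2\pi l/k,2\pi)$, for all $(k,l)$ in a nonempty open set.
\end{thm}

After rescaling, the first statement concerns a force proportional to
$\sin Ny\;e_1$ on the standard torus. In the second, the torus is a long
rectangle that contains one period of the force, with its horizontal sides
glued after a shift. In three dimensions no upper bound on $R$ is needed.

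\begin{thm}\label{thm:3d}
Let $R>\sqrt2$. For all sufficiently large integers $N$, equation
(\ref{eq:NS}) on $\R^3/2\pi N\Z^3$ has a compact invariant set of smooth
solutions with positive topological entropy.
\end{thm}

The force contains nothing to adjust, so the chaos has to be found in the
equation as it stands. We find it by showing that (\ref{eq:KS}) is a limit of
(\ref{eq:NS}). For $R>\sqrt2$ there is an oblique direction in which the eddy
viscosity vanishes. Long waves close to this direction converge, after
rescaling, to solutions of (\ref{eq:KS}), with any $\nu>0$ we wish
(Theorem~\ref{thm:limit}). Oddness in (\ref{eq:KS}) corresponds to the exact
symmetry $v(-x,-y)=-v(x,y)$ of (\ref{eq:NS}).

A horseshoe need not attract anything. A second mechanism, based on the same
estimates, gives a strange attractor.

\begin{thm}\label{thm:lorenz}
For every sufficiently large even $n$ there is a nonempty open set of triples
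$(k,l,R)$, with $R=\sqrt2+O(1/n)$, for which the following holds. On the
torus with dual lattice $\Z(k,l)+\Z(0,1/n)$, and in the class
$v(-x,-y)=-v(x,y)$, equation (\ref{eq:NS}) has a locally attracting
three-dimensional invariant manifold that carries a Lorenz attractor.
\end{thm}

Two computer-assisted results are quoted, as Theorems~\ref{thm:WZ} and
\ref{thm:CTZ}. The first is used for Theorems~\ref{thm:2d} and \ref{thm:3d},
and the second for Theorem~\ref{thm:lorenz}. No other computation by machine
is involved.

Some questions remain open. We do not treat planar flows with $R>2$, and we
give no explicit bound on $N$. We make no claim about the stability of the
Lorenz attractor under perturbations that break its symmetry class.

\section{The Method}

In each case we identify a limit system that is known to be chaotic, and show
that the chaos survives in the full equation. This section contains the parts
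of the argument that do not depend on fluid mechanics.

\subsection{The Kuramoto--Sivashinsky Horseshoe}

Put $u=\sum_j ia_je^{ijx}$ with $a_{-j}=-a_j\in\R$. Then (\ref{eq:KS})
becomes
\begin{equation}\label{eq:ladder}
\dot a_j=(j^2-\nu j^4)a_j-j\sum_{i\in\Z}a_ia_{j-i},\qquad j\ge1,
\end{equation}
which we abbreviate as $\dot a=Aa+B(a,a)$. It generates a smooth semiflow
$S(\tau)$ on $X=\ell^1$. Bounded sets stay bounded for finite times, and
$S(\tau)$ is compact and injective for $\tau>0$.

We recall the terminology of \cite{WZ1,WZ2} for one exit direction. An
\emph{h-set} is a compact set of the form $[-1,1]\times T$ in suitable
coordinates, with $T$ convex. Its \emph{faces} are $\{\pm1\}\times T$, and we
call a continuum \emph{horizontal} if it meets both. If $N$ \emph{covers}
$N'$ under a map $f$, then $f(N)\subset\R\times T'$, and the two faces of $N$
are mapped beyond opposite faces of $N'$. Hence every horizontal continuum in
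$N$ has a subcontinuum whose image is horizontal in $N'$.

The \emph{cone conditions} on a loop of coverings have two consequences. An
orbit that follows the loop for all positive (or all negative) times
converges to the periodic orbit in the loop. Two distinct points whose
backward orbits follow the loop have different first coordinates.

\begin{thm}[{\cite[Lemma 10]{WZ1}, \cite[Sections 2--3]{WZ2}}]\label{thm:WZ}
Let $\nu=0.1212$. There are distinct hyperbolic periodic orbits
$\Gamma^1,\Gamma^2$ of (\ref{eq:ladder}), each with one unstable direction,
and h-sets $N^1,N^2$ with one exit direction, lying in Poincar\'e sections
and compact in $X$, with the following properties. There is a loop of
coverings by Poincar\'e maps from $N^i$ to itself along $\Gamma^i$, and it
satisfies the cone conditions. There are chains of coverings from $N^1$ to
$N^2$ and from $N^2$ to $N^1$.
\end{thm}

These h-sets have empty interior in $X$. We need a version that tolerates
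errors in all directions. Let $z$ be the periodic point in $N^1$, and put
$\rho=\dist(\Gamma^1,\Gamma^2)/6$.

\begin{lem}\label{lem:cross}
There are $C^1$ coordinates $(\pi_u,\pi_s)$ near $z$ in $X$, with $\pi_u$
real valued, and sets
\[
V_0=\{|\pi_u|\le1,\ \|\pi_s\|\le1\},\qquad
V_1=\{\pi_u\in J,\ \|\pi_s\|\le\xi\},
\]
where $J\subset[-1,1]$ is a closed interval and $0<\xi<1$. There are also
bounded continuous functions $\tau_i:V_i\to[1,\infty)$ such that the maps
$F_i(a)=S(\tau_i(a))a$ take values well inside the coordinate domain and
satisfy the following.
\begin{description}
\item[H1] $\pi_uF_0(a)$ has the sign of $\pi_ua$,
$|\pi_uF_0(a)|\ge2|\pi_ua|$, and $\|\pi_sF_0(a)\|\le\frac12\|\pi_sa\|$.
Moreover, $\dist(S(\tau)a,\Gamma^1)\le\rho/2$ for
$0\le\tau\le\tau_0(a)+1$.
\item[H2] $F_1(V_1)\subset\frac12V_0$. On one end of $V_1$ we have
$\pi_uF_1\le-2\xi$, and on the other $\pi_uF_1\ge2\xi$. For each $a\in V_1$
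there is $\tau\le\tau_1(a)$ with $\dist(S(\tau)a,\Gamma^1)\ge4\rho$.
\end{description}
\end{lem}

\begin{proof}
Extend the Poincar\'e map of $\Gamma^1$ to a neighborhood of $z$ in $X$ by
flowing to the section. This adds a zero multiplier. Straighten its local
stable and unstable manifolds, let $F_0$ be a high even iterate, and take
$V_0$ small. This gives {\bf H1}.

Let $f$ be the map of the loop at $N^1$. Let $W$ be the set of points of
$N^1$ whose whole backward orbit follows this loop. A Hausdorff limit of
horizontal continua that have followed the loop longer and longer is a
horizontal continuum in $W$. By the cone conditions, $W$ is therefore an arc
in the unstable manifold of $z$. It contains $z$ in its interior, and its
ends $w_\pm$ lie on the two faces.

By compactness there is $m_0$ such that every point which follows the loop
$m_0$ times forward and $m_0$ times backward lies in $\frac14V_0$. We may
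also assume that $f^{-m_0}W\subset V_0\cap\{\pi_s=0\}$. The points
$f^{-m_0}w_\pm$ lie on opposite sides of $\{\pi_u=0\}$.

Let $g$ be the map of a chain which goes from $N^1$ to $N^2$, follows the
loop at $N^2$ many times, and returns to $N^1$. We may assume that all orbits
following this chain reach distance $5\rho$ from $\Gamma^1$. For each $m$
there is an arc $I_m\subset W$ that follows this chain and then the loop at
$N^1$ $m$ times, and whose ends arrive on opposite faces. As $m\to\infty$,
the ends of $f^{m-m_0}g(I_m)$ tend to $f^{-m_0}w_\pm$. For $m\ge2m_0$ this
whole arc lies in $\frac14V_0$.

Fix a large $m$. Put $J\times\{0\}=f^{-m_0}I_m$ and
$F_1=f^{m-m_0}gf^{m_0}$ on this arc. Extend the flight time continuously to a
neighborhood of the arc. Then {\bf H2} holds for small $\xi$.
\end{proof}

\subsection{A Singular Perturbation Result}

\begin{defn}\label{def:conv}
{\em Let $S_\eps$ be semiflows on a Banach space $Y$, compact for positive
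times. Let $E:X\to Y$ and $\Pi:Y\to X$ be bounded linear maps with
$\Pi E=I$. We say that $S_\eps$ \emph{converges} to $S$ if, for all $M>0$
and $0<\tau_*<T$,
\[
\sup_{\|U\|\le M,\ \tau_*\le\tau\le T}
\|S_\eps(\tau)U-E\,S(\tau)\Pi U\|\longrightarrow0 .
\]}
\end{defn}

\begin{prop}\label{prop:lift}
If $S_\eps$ converges to $S$ and $\nu=0.1212$, then for small $\eps$ the
semiflow $S_\eps$ has a compact invariant set of positive topological
entropy.
\end{prop}

\begin{proof}
Choose $M$ with $\|Ea\|\le M-1$ on $V_0\cup F_0(V_0)$. For $\|U\|\le M$ and
$\Pi U\in V_i$, define a \emph{step of type $i$} by
\[
\tilde F_i(U)=S_\eps(\tau_i(\Pi U))U .
\]
For small $\eps$ we have $\|\tilde F_iU\|\le M$, and the coordinates of
$\Pi\tilde F_iU$ and $F_i\Pi U$ differ by at most $\xi/4$.

Call a path in $\{\|U\|\le M\}$ \emph{$c$-spanning} if its projection lies in
$V_0$ and $\pi_u\le-c$ at one end, $\pi_u\ge c$ at the other. Let
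$\xi\le c\le1$. By {\bf H1}, the $\tilde F_0$-image of a $c$-spanning path
contains a $\min(3c/2,1)$-spanning path. Hence there is $n_0$ such that any
$n\ge n_0$ steps of type $0$ turn a subpath of a $\xi$-spanning path into a
$1$-spanning path with $\|\pi_s\|\le2^{-n}+\xi/2\le\xi$. By {\bf H2}, a step
of type $1$ turns a subpath of the latter into a $\xi$-spanning path.

Let $T$ bound the durations of all steps. Fix $n_1\ge\max(n_0,3T)$ and
$n_2>n_1T+2T$. A \emph{block} is one step of type $1$ followed by $n_1$ or
$n_2$ steps of type $0$. Starting from the path $E(\{\pi_s=0\}\cap V_0)$, we
realize every finite sequence of blocks by an orbit. By compactness, every
two-sided sequence is realized by a full orbit, and these orbits lie in a
compact invariant set.

Along these orbits, $\dist(\Pi U,\Gamma^1)\le\rho$ throughout each step of
type $0$. Here the first unit of time in a step is controlled by applying
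Definition~\ref{def:conv} to the preceding step. In each step of type $1$ the
distance reaches $3\rho$.

Suppose two such orbits begin a block at time $0$, and their projections stay
$\rho$-close. Then every step of type $1$ of either orbit overlaps exactly
one such step of the other. Corresponding gaps between these steps differ by
at most $2T$, so the two sequences of blocks agree. Thus there are $2^m$
uniformly separated orbits on a time interval of length $(m+1)(n_2+1)T$, and
the entropy is positive.
\end{proof}

\subsection{Resonant Triads}

The second limit system is that of Shimizu and Morioka,
\begin{equation}\label{eq:SM}
\dot\xi_1=\xi_2,\qquad \dot\xi_2=(1-\xi_3)\xi_1-\alpha_2\xi_2,\qquad
\dot\xi_3=-\alpha_1\xi_3+\xi_1^2 .
\end{equation}

\begin{thm}[\cite{CTZ}]\label{thm:CTZ}
For a nonempty open set of $\alpha_1,\alpha_2>0$, system (\ref{eq:SM}) has a
Lorenz attractor.
\end{thm}

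The term refers to the geometric model of \cite{ABS}. Its defining conditions
persist under $C^2$-small perturbations on a bounded trapping region.

\begin{prop}\label{prop:triad}
Consider a sufficiently smooth family of vector fields
\[
\dot x=\lambda_1x+c_1yz+\cdots,\qquad \dot y=\lambda_2y+c_2xz+\cdots,\qquad
\dot z=\lambda_3z+c_3xy-c_4z^3+\cdots,
\]
parametrized by $\lambda\in\R^3$ near $0$. The dots denote the remaining
terms of order at least three. Assume that the fields commute with changing
the signs of any two coordinates, and that at $\lambda=0$
\[
c_1c_2<0<c_1c_3,\qquad c_4>0 .
\]
Then there is a Lorenz attractor, arbitrarily close to the origin, for an
open set of arbitrarily small $\lambda$.
\end{prop}

\begin{proof}
Rescale the coordinates so that $(c_1,c_2,c_3)=(1,-1,1)$ at $\lambda=0$. Fix
$\alpha_1,\alpha_2$ as in Theorem~\ref{thm:CTZ}. For small $\delta>0$ put
$\sigma=2c_4\delta^2/\alpha_1$.

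The $z$-axis is invariant. Choose $\lambda_3=c_4\delta^2+O(\delta^3)$ so that
$(0,0,\delta)$ is an equilibrium. Put $w=(x,y)$ and $\zeta=z-\delta$, and
write $\lambda_i=\delta\ell_i$ for $i=1,2$. By symmetry,
\begin{align*}
\dot w&=Mw+\zeta\,(y,-x)+O(\delta|\zeta||w|+\zeta^2|w|+|w|^3),\\
\dot\zeta&=-\alpha_1\sigma\zeta+xy+O(\delta^3|\zeta|+\delta|w|^2+\zeta^2
+|\zeta||w|^2+|w|^4),
\end{align*}
where
\[
M/\delta=\begin{pmatrix}\ell_1&1\\-1&\ell_2\end{pmatrix}+O(\delta).
\]
The map $\ell\mapsto(\ell_1+\ell_2,\ \ell_1\ell_2+1)$ has a regular zero at
$(-1,1)$. So we can choose $\ell=(-1,1)+O(\delta)$ with
$\operatorname{tr}M=-\alpha_2\sigma$ and $\det M=-\sigma^2$.

Let $\varphi(w)=(x+y)/2$ and $a^2=\sigma^3/2\delta$. Use the time $\sigma t$
and the coordinates
\[
a\xi_1=\varphi(w),\qquad a\sigma\xi_2=\varphi(Mw),\qquad
\zeta=\sigma^2\xi_3/2\delta .
\]
On bounded sets of $\xi$ we have $w=a\xi_1(1,1)+O(a\delta)$,
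$\zeta=O(\delta^3)$ and $a^2=O(\delta^5)$. Also
\[
M^2=\sigma^2-\alpha_2\sigma M,\qquad
\varphi(M(1,-1))=-2\delta+O(\delta^2).
\]
Substitution gives (\ref{eq:SM}) up to $O(\delta)$. Each remainder is a
monomial times a smooth function of the unscaled variables, so the same bound
holds in $C^2$. Now apply Theorem~\ref{thm:CTZ}.
\end{proof}

\subsection{Remarks on Related Work}

The continued fractions of Section~\ref{sec:est} go back to Meshalkin and
Sinai \cite{MS}. Yudovich \cite{Y} proved that steady secondary flows
bifurcate. Long waves along the $x$-axis obey a Cahn--Hilliard equation
\cite{Ne,Si}, justified in \cite{Sch}. That equation is a gradient system and
cannot supply chaos.

Oblique long waves were studied formally in \cite{Si,DF,GVF}. The eddy
viscosity in (\ref{eq:mu}) is known from that work, and quadratic
Reynolds-stress terms like the one in Lemma~\ref{lem:quad} occur there as
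well. Chaos in (\ref{eq:NS}) has long been observed numerically \cite{PSF}.

Periodic solutions of the Navier--Stokes equations were validated in
\cite{BBLV}. The recent preprint \cite{NSC} obtains a homoclinic tangle and
positive entropy for these equations on tori. We therefore claim no priority
for the existence of chaotic Navier--Stokes solutions as such. To our
knowledge, the three theorems above for Kolmogorov's force are new.

The passage from a topological crossing to entropy follows \cite{BW,KY}. The
scaling in Proposition~\ref{prop:triad} is of the kind used in \cite{SST,Ru}.

\section{Estimates for Kolmogorov's Flow}\label{sec:est}

Write $v=(-\psi_y,\psi_x)$ and
\[
\psi=R\cos y+\sum_{q\ne0}\psi_qe^{iq\cdot(x,y)},\qquad \psi_q=\psi_{-q}\in\R .
\]
This is the symmetry class of Theorem~\ref{thm:lorenz}. Put $e=(0,1)$ and
\[
T(q,r)=(q\times r)(|r|^2-|q|^2),\qquad q\times r=q_xr_y-q_yr_x .
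\]
The vorticity equation reads
\begin{multline}\label{eq:four}
|p|^2\dot\psi_p=-|p|^4\psi_p
+\tfrac R2p_x\bigl[(|p+e|^2-1)\psi_{p+e}-(|p-e|^2-1)\psi_{p-e}\bigr]\\
+\tfrac12\sum_{q+r=p}T(q,r)\psi_q\psi_r .
\end{multline}

Norms will be $\ell^1$ norms of the velocity coefficients $u_q=|q|\psi_q$.
In these variables we write (\ref{eq:four}) as $\dot u=Lu+Q(u,u)$, with $Q$
symmetric. Let $D$ be multiplication by $|q|$. We have
\[
|q\times r|\le|q+r|\min(|q|,|r|),\qquad
\bigl||r|^2-|q|^2\bigr|\le2|q+r|\max(|q|,|r|).
\]
Therefore, on every lattice of wave vectors,
\begin{equation}\label{eq:Q}
\|D^{-1}Q(u,u')\|\le\|u\|\,\|u'\| .
\end{equation}
For the same reason $L=-D^2+DL'$ with $\|L'\|\le2R$. Duhamel's formula and
the singular Gronwall inequality give
\begin{equation}\label{eq:smooth}
\|e^{tL}\|\le C,\qquad \|e^{tL}D\|\le Ct^{-1/2}\qquad(0<t\le1).
\end{equation}

The operator $L$ is a direct sum of operators $L_p$, which act on the
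\emph{chains} $p+\Z e$. If $p_x=0$, then $L_p=-D^2$. For
$p=(k,l)=\varrho(\cos\theta,\sin\theta)$ put
\[
\kappa=\varrho^2,\qquad \eta=\sin^2\theta,\qquad \beta=R^2k^2/4,
\]
\[
K_m=|p+me|^2,\qquad s_m=K_m-1,\qquad d_m=K_m(K_m+\lambda).
\]
In the $\psi$ variables, an eigenvector $\phi$ of $L_p$ with eigenvalue
$\lambda$ satisfies
\begin{equation}\label{eq:eig}
d_m\phi_m=\tfrac R2k\,(s_{m+1}\phi_{m+1}-s_{m-1}\phi_{m-1}),\qquad m\in\Z .
\end{equation}
When the equations with $m\ne0$ can be eliminated, they give
\begin{equation}\label{eq:cf}
D_{\pm m}\phi_{\pm m}=\mp\tfrac R2k\,s_{\pm(m-1)}\phi_{\pm(m-1)},\qquad
D_{\pm m}=d_{\pm m}+\frac{\beta s_{\pm m}s_{\pm(m+1)}}{D_{\pm(m+1)}}
\end{equation}
for $m\ge1$. The equation with $m=0$ then becomes
\begin{equation}\label{eq:char}
\kappa(\kappa+\lambda)=\beta(1-\kappa)
\Bigl(\frac{s_1}{D_1}+\frac{s_{-1}}{D_{-1}}\Bigr),\qquad
s_{\pm1}=\kappa\pm2l .
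\end{equation}
In this section $R\le2$. We use the notation $g(s)=s/(1+s)^2$ and
\begin{align}
\mu(\theta)&=-1+\tfrac{R^2}2(1-\eta)(1-8\eta),\label{eq:mu}\\
h(\theta)&=\tfrac{R^2}4(1-\eta)
\bigl(6-88\eta+128\eta^2+\tfrac38R^2\eta(1-\eta)\bigr).\nonumber
\end{align}

\subsection{Small $p$}

\begin{lem}\label{lem:small}
There is $\varrho_0>0$ such that, for $0<\varrho\le\varrho_0$, the operator
$L_p$ has a simple real eigenvalue
\begin{equation}\label{eq:lambda}
\lambda(p)=\mu(\theta)\varrho^2(1+O(\varrho^2))-h(\theta)\varrho^4
+O(\varrho^5),
\end{equation}
whose spectral projection $P_p$ satisfies
\[
\|e^{tL_p}(I-P_p)\|\le Ce^{-t/2},\qquad \|P_pD\|\le C\varrho .
\]
Both $\lambda(p)$ and $P_p$ are analytic in $(\varrho,\theta,R)$ up to
$\varrho=0$. At $\varrho=0$, the vector $P_pu$ has entries $u_0$ at $m=0$,
$\pm\frac R2\cos\theta\;u_0$ at $m=\pm1$, and zero elsewhere.
\end{lem}

\begin{proof}
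In the $u$ variables, $L_p$ has diagonal entries $-K_m$ and off-diagonal
entries
\[
(L_p)_{m,m\pm1}=\pm\frac{Rk\,s_{m\pm1}}{2\sqrt{K_mK_{m\pm1}}} .
\]
Since $k/\sqrt{K_0}=\cos\theta$, this is an analytic family with fixed domain
up to $\varrho=0$. At $\varrho=0$ the diagonal is $-m^2$. The only other
nonzero entries are $\pm\frac R2\cos\theta$, in positions $(\pm1,0)$.
Analytic perturbation theory gives everything except (\ref{eq:lambda}) and
the bound on $P_pD$.

Put $\phi_0=1$. For small $p$ and $\lambda$, a Neumann series solves the
equations (\ref{eq:eig}) with $m\neq0$, analytically in $(p,\lambda)$. It
gives (\ref{eq:cf}) with
\[
D_{\pm1}=d_{\pm1}+\beta s_{\pm1}\bigl(\tfrac3{16}+O(\varrho+|\lambda|)\bigr).
\]
Since $s_1+s_{-1}=2\kappa$, the last factor in (\ref{eq:char}) has
$\lambda$-derivative $O(\varrho^2)$ when $\lambda=O(\varrho)$. At $\lambda=0$
this factor equals
\begin{multline*}
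\sum_\pm\bigl(g(s_{\pm1})-\tfrac3{16}\beta s_{\pm1}^2\bigr)+O(\varrho^5)\\
=2\kappa-16l^2-4\kappa^2+72\kappa l^2-128l^4-\tfrac32\beta l^2+O(\varrho^5).
\end{multline*}
Inserting $l^2=\kappa\eta$ and $\beta=R^2\kappa(1-\eta)/4$ into
(\ref{eq:char}) yields (\ref{eq:lambda}).

The transpose of (\ref{eq:eig}) is solved by
$\chi_m=(-1)^ms_m\phi_m/s_0$, as substitution shows. We have
$\phi_0=\chi_0=1$ and
\begin{equation}\label{eq:vectors}
\phi_{\pm1}=\pm\tfrac R2k+O(\varrho^2),\qquad
\chi_{\pm1}=Rkl+O(\varrho^3).
\end{equation}
For $|m|\ge2$, both $\phi_m$ and $\chi_m$ are $O((C\varrho)^{|m|+1})$. In the
$\psi$ variables,
\begin{equation}\label{eq:proj}
P_p\psi=\frac{\sum_mK_m\chi_m\psi_m}{\sum_mK_m\chi_m\phi_m}\,\phi,\qquad
\sum_mK_m\chi_m\phi_m=\kappa+O(\varrho^3).
\end{equation}
Now $K_m\chi_m=O(\varrho^2)$ uniformly in $m$, and $\phi$ has velocity norm
$O(\varrho)$. Hence $\|P_pD\|\le C\varrho$.
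\end{proof}

\subsection{Arbitrary $p$}

We must also exclude instabilities, possibly oscillatory, at wave vectors
that are not small.

\begin{lem}\label{lem:global}
Let $k\ne0$ and $|l|\le\frac12$. Assume that $R\le\frac32$, or that $R\le2$
and $\eta\le\frac1{16}$. If $L_p$ has an eigenvalue with $\Re\lambda\ge0$,
then $\kappa<1$ and
\begin{equation}\label{eq:nec}
\tfrac{R^2}2(1-\eta)(1-\kappa)\ge1 .
\end{equation}
If $\eta\le\frac1{16}$, then also $\kappa\le\mu(\theta)$.
\end{lem}

In particular, the laminar flow is linearly stable on every planar torus when
$R\le\sqrt2$.

\begin{proof}
By symmetry assume $k>0$ and $l\ge0$. Suppose $\kappa\ge1$, so that all
$s_m\ge0$. Multiply (\ref{eq:eig}) by $s_m\bar\phi_m$, sum, and take real
parts. This gives $\sum s_m\Re d_m|\phi_m|^2=0$, and then (\ref{eq:eig})
gives $\phi=0$. So $\kappa<1$ and $\beta<1$.

We claim that
\begin{equation}\label{eq:key}
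\kappa^2\le\beta(1-\kappa)\bigl(g(\kappa+2l)+g(\kappa-2l)\bigr).
\end{equation}
If this holds for some $R$, it holds for all larger $R$. At $R=0$ the
spectrum is negative. So, after decreasing $R$, we may assume that
$\lambda=i\omega$ with $\omega\ge0$.

\smallskip
\emph{Elimination.} Let $\Omega_m$ be the set of complex $\zeta$ with
$\Re\zeta\ge K_m^2$ and $0\le\Im\zeta\le K_m\omega$. For $m\ge1$ we have
$0\le s_m\le s_{m+1}$. Therefore
\[
\zeta\longmapsto d_m+\beta s_ms_{m+1}/\zeta
\]
maps $\Omega_{m+1}$ into $\Omega_m$, with Lipschitz constant at most $1/16$.
The continued fractions thus converge, and $D_m\in\Omega_m$.

By (\ref{eq:eig}), the defects
$\Delta_m=D_m\phi_m+\frac R2ks_{m-1}\phi_{m-1}$ satisfy
\[
\Delta_m=\tfrac R2k\,s_{m+1}\Delta_{m+1}/D_{m+1},
\qquad\text{so}\qquad |\Delta_m|\le\tfrac14|\Delta_{m+1}| .
\]
They grow at most polynomially, so they vanish. The same argument applies for
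$m\le-2$, and for $m=-1$ if $s_{-1}\ge0$. In that case (\ref{eq:char}) holds,
and its real part gives (\ref{eq:key}).

\smallskip
\emph{The case $s_{-1}=-\sigma<0$.} Write $K=K_{-1}=1-\sigma$. Since
$D_{-2}\in\Omega_{-2}$,
\[
\Re D_{-1}\ge K^2-\beta\sigma/4,\qquad
0\le\Im D_{-1}\le\omega(K+\beta\sigma/4).
\]
We have $K^2\ge4k^2(1-l)^2\ge k^2\ge\beta$. Hence $\Re D_{-1}>0$, and
(\ref{eq:char}) holds again.

Suppose $R\le\frac32$ and $l\ge\frac15$. The real part of (\ref{eq:char})
gives $\kappa^2\le\beta/4\le\frac9{64}k^2$. This contradicts
$\kappa^2\ge4k^2l^2\ge\frac4{25}k^2$.

Two cases remain. If $R\le\frac32$ and $l<\frac15$, then
$\sigma+k^2=2l-l^2\le0.36$. If $R\le2$ and $\eta\le\frac1{16}$, then
$\sigma=2\varrho\sqrt\eta-\varrho^2\le\frac1{16}$. In both cases
\[
K\ge0.64,\qquad \beta\sigma/4\le0.02,\qquad R^2\sigma/4\le0.21 .
\]
Since $\Im(1/D_1)\le0$, the imaginary part of (\ref{eq:char}) gives
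\[
\kappa\omega\le\beta\sigma\frac{\Im D_{-1}}{|D_{-1}|^2}
\le0.21\,\kappa\omega\,\frac{0.66}{(0.64^2-0.02)^2}\le0.92\,\kappa\omega .
\]
So $\omega=0$. Now $D_1\ge K_1^2$ and $0<D_{-1}\le K^2$. Thus
$s_{\pm1}/D_{\pm1}\le g(s_{\pm1})$, which proves (\ref{eq:key}).

\smallskip
\emph{Conclusion.} The function $g$ is concave on $(-1,2)$, so the sum in
(\ref{eq:key}) is at most $2\kappa$. This gives (\ref{eq:nec}). Explicitly,
the sum equals
\[
2\kappa\,\frac{H-8\eta}{H^2},\qquad H=1+(2-4\eta)\kappa+\kappa^2 .
\]
If $\eta\le\frac1{16}$, then $H\ge1\ge16\eta$, so
$(H-8\eta)/H^2\le1-8\eta$. In this case (\ref{eq:key}) gives
$1\le(1-\kappa)(1+\mu)$, and hence $\kappa\le\mu$.
\end{proof}

\subsection{The Quadratic Term}

Let $q$, $r$ and $p=q+r$ be nonzero, of length at most
$\varrho\le\varrho_0$. Superscripts indicate the chain to which an
eigenvector belongs. Put
\[
C(q,r)=\sum_{m,m'}\chi^p_{m+m'}\,T(q+me,r+m'e)\,\phi^q_m\phi^r_{m'} .
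\]
By (\ref{eq:proj}), the ordered pair of modes $\phi^q,\phi^r$ drives the mode
$\phi^p$ with coefficient $\frac12C(q,r)|p|^{-2}(1+O(\varrho))$.

\begin{lem}\label{lem:quad}
$C(q,r)=(q\times r)(|r|^2-|q|^2)+R^2q_xr_xp_xp_y+O(\varrho^6)$.
\end{lem}

\begin{proof}
The sum is an analytic function of $q$, $r$ and the three eigenvalues. The
eigenvalues are $O(\varrho^2)$, so we assign them degree two. The sum is even
in $(q,r)$, because $\phi_m(-p,\lambda)=\phi_{-m}(p,\lambda)$. It therefore
suffices to find the terms of degree at most four.

We use (\ref{eq:vectors}), the bounds following it, and
\[
(q+me)\times(r+m'e)=q\times r+m'q_x-mr_x .
\]
Only the following pairs $(m,m')$ contribute.
\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
$(m,m')$ & $\chi^p$ & $T$ & $\phi^q\phi^r$\\ \hline
$(0,0)$ & $1$ & $T(q,r)$ & $1$\\
$(\pm1,\mp1)$ & $1$ & $2p_xp_y$ & $-\frac14R^2q_xr_x$\\
$(\pm1,0)$ & $Rp_xp_y$ & $\pm r_x$ & $\pm\frac12Rq_x$\\
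$(0,\pm1)$ & $Rp_xp_y$ & $\pm q_x$ & $\pm\frac12Rr_x$\\ \hline
\end{tabular}
\end{center}
The last three rows add up to $(-1+1+1)R^2q_xr_xp_xp_y$.
\end{proof}

For collinear wave vectors the first term of $C(q,r)$ vanishes. The second
survives exactly when their direction is oblique, and it produces the
Kuramoto--Sivashinsky nonlinearity.

\section{The Proof of Chaos}

Fix $\sqrt2<R\le2$ and $\nu>0$. The function $(1-\eta)(1-8\eta)$ decreases
from $1$ to $15/32$ on $[0,\frac1{16}]$. Hence $\mu$ has a simple zero
$\theta_0\in(0,\pi/2)$ with $\sin^2\theta_0<\frac1{16}$. On the same interval
$6-88\eta+128\eta^2\ge1$, so $h(\theta_0)>0$. Put
\[
\delta_0=h(\theta_0)/\nu,\qquad
\gamma=\tfrac{R^2}2\cos^3\theta_0\sin\theta_0>0 .
\]

For $(\eps,\delta)$ near $(0,\delta_0)$ with $\eps>0$, define $\theta$ near
$\theta_0$ and the vector $p$ by
\[
\mu(\theta)=\delta\eps^2,\qquad p=\eps(\cos\theta,\sin\theta).
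\]
We consider (\ref{eq:four}) on the lattice $\Z p+\Z e$. Let $Y$ be the
$\ell^1$ space of the coefficients $u_{j,m}=u_{jp+me}$. For $j\ge1$ put
\[
(\Pi u)_j=u_{j,0},\qquad (Ea)_{j,0}=a_j,\qquad
(Ea)_{j,\pm1}=\pm\tfrac R2\cos\theta_0\;a_j .
\]
The other entries of $Ea$ are zero or determined by evenness. Rescale by
\[
u=-\delta\eps^3\gamma^{-1}U,\qquad \tau=\delta\eps^4t .
\]
The equation becomes
\[
U_\tau=L_\eps U+Q_\eps(U,U),\qquad L_\eps=\frac{L}{\delta\eps^4},\qquad
Q_\eps=-\frac{Q}{\gamma\eps}.
\]
Let $S_\eps$ be its semiflow.

\begin{thm}\label{thm:limit}
As $(\eps,\delta)\to(0,\delta_0)$, the Navier--Stokes semiflow $S_\eps$
converges to the Kuramoto--Sivashinsky semiflow $S$ in the sense of
Definition~\ref{def:conv}.
\end{thm}

\begin{proof}
Let $\mathcal P$ be the direct sum of the projections $P_{jp}$ with
$0<|j|\eps\le\varrho_0$.

\smallskip
\emph{The fast modes.} We claim that, uniformly in the parameters,
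\begin{equation}\label{eq:fast}
\|e^{tL}(I-\mathcal P)\|\le Ce^{-ct},\qquad
\|e^{tL}(I-\mathcal P)D\|\le Ct^{-1/2}e^{-ct}.
\end{equation}
An $\ell^1$ operator norm is the supremum of the norms on the chains. We
prove the first bound chain by chain.
\begin{itemize}
\item For $j=0$ the operator is diagonal, with entries $-m^2\le-1$.
\item For $0<|j|\eps\le\varrho_0$, use Lemma~\ref{lem:small}.
\item For $|j|\eps\ge\varrho_1$ with $\varrho_1$ large, $D$ is large on the
whole chain. The bound follows from $L=-D^2+DL'$ and Duhamel's formula.
\item For $\varrho_0\le|j|\eps\le\varrho_1$, the spectrum lies in the open
left half-plane as soon as $\mu(\theta)<\varrho_0^2$. This is
Lemma~\ref{lem:global}: if $|jp_x|<1$, then $|jp_y|<\frac12$, and if
$|jp_x|\ge1$, then all $K_m\ge1$. These operators belong to a compact
continuous family of sectorial operators with compact resolvent, so the decay
is uniform.
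\end{itemize}
The second bound in (\ref{eq:fast}) follows from the first and
(\ref{eq:smooth}).

\smallskip
\emph{The slow modes.} Take $\varrho_0$ small enough. By (\ref{eq:lambda}),
\begin{equation}\label{eq:slow}
\frac{\lambda(jp)}{\delta\eps^4}\le Cj^2-cj^4\quad(|j|\eps\le\varrho_0),
\qquad
\frac{\lambda(jp)}{\delta\eps^4}\to j^2-\nu j^4\quad(j\text{ fixed}).
\end{equation}

\smallskip
\emph{The Duhamel operators.} Fix $T$. For $0<\tau\le T$ we claim:
\begin{description}
\item[(a)] $\|e^{\tau L_\eps}\|\le C$ and
$\|e^{\tau L_\eps}Q_\eps(U,U')\|\le C\tau^{-1/2}\|U\|\|U'\|$.
\item[(b)] $e^{\tau L_\eps}\to Ee^{\tau A}\Pi$ in operator norm.
\item[(c)] $e^{\tau L_\eps}Q_\eps(Ea,Ea)\to Ee^{\tau A}B(a,a)$, uniformly for
$a$ in compact subsets of $X$.
\end{description}
The limits are uniform for $\tau\ge\tau_*>0$.

The first bound in (a) follows from (\ref{eq:fast}) and (\ref{eq:slow}). For
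the second, use (\ref{eq:Q}). The fast modes contribute at most
$C\eps^{-1}t^{-1/2}\le C\eps\tau^{-1/2}$. Since $\|P_{jp}D\|\le C|j|\eps$,
the slow modes contribute at most
\[
C\sup_j|j|e^{(Cj^2-cj^4)\tau}\le C\tau^{-1/4}.
\]
Statement (b) follows from (\ref{eq:fast}), (\ref{eq:slow}) and the formula
for $P_p$ at $\varrho=0$.

By (a), it is enough to prove (c) for finitely supported $a$. The fast part
tends to zero by (\ref{eq:fast}). In the $\psi$ variables, $Ea$ is
$\sum_i(a_i/i\eps)\phi^{ip}$, up to an error of velocity norm $O(\eps)$. By
(a), this error can be neglected. By Lemma~\ref{lem:quad}, the $j$-th slow
velocity coefficient of $Q(Ea,Ea)$ is then
\[
j\eps\sum_{i\neq0,j}\frac{R^2\,i(j-i)j^2\eps^4\cos^3\theta\sin\theta}
{2j^2\eps^2}\cdot\frac{a_ia_{j-i}}{i(j-i)\eps^2}+o(\eps)
=\gamma\eps j\sum_ia_ia_{j-i}+o(\eps).
\]
Division by $-\gamma\eps$ gives $B(a,a)_j$, as required.

\smallskip
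\emph{Conclusion.} Let $\|U_0\|\le M$. Put $a(\tau)=S(\tau)\Pi U_0$ and
$Z(\tau)=S_\eps(\tau)U_0-Ea(\tau)$. Subtracting the two Duhamel formulas
gives
\[
Z(\tau)=r(\tau)+\int_0^\tau e^{(\tau-s)L_\eps}Q_\eps(Z+2Ea,Z)(s)\,ds,
\]
where
\begin{multline*}
r(\tau)=(e^{\tau L_\eps}-Ee^{\tau A}\Pi)U_0\\
+\int_0^\tau\bigl[e^{(\tau-s)L_\eps}Q_\eps(Ea,Ea)
-Ee^{(\tau-s)A}B(a,a)\bigr](s)\,ds .
\end{multline*}
The values $a(s)$ are bounded on $[0,T]$. For $s\ge s_*>0$ they lie in a
compact set that does not depend on $U_0$. By (a)--(c), $\|r\|$ is bounded by
a constant $M'$, and $r\to0$ uniformly in $U_0$ on each $[\tau_*,T]$.

As long as $\|Z\|\le M'+1$, (a) and the singular Gronwall inequality give
\[
\|Z(\tau)\|\le\|r(\tau)\|+C\int_0^\tau(\tau-s)^{-1/2}\|r(s)\|\,ds
=\|r(\tau)\|+o(1).
\]
By continuity this estimate holds on all of $[0,T]$, which proves the
theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2d}]
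Take $\nu=0.1212$. By Theorem~\ref{thm:limit} and
Proposition~\ref{prop:lift}, there is a compact invariant set of positive
entropy for all $(\eps,\delta)$ close to $(0,\delta_0)$ with $\eps>0$. It
consists of smooth bounded full solutions. Hence it lies in the global
attractor, on which the topologies of $Y$ and $L^2$ agree.

The corresponding vectors $p=(k,l)$ fill a nonempty open set $\mathcal O_R$.
The lattice $\Z p+\Z e$ is dual to the periods $(2\pi/k,0)$ and
$(-2\pi l/k,2\pi)$. This proves the second statement. For all large $N$, the
set $\mathcal O_R$ contains a point of $N^{-1}\Z^2$. The solutions for that
point are $2\pi N$-periodic in both variables, which proves the first
statement.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:3d}]
We use the reduction behind Squire's theorem. Choose integers $n_1,n_3$ such
that the unit vector $b=(n_1,0,n_3)/n_*$, where $n_*=(n_1^2+n_3^2)^{1/2}$,
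satisfies
\[
R':=R\,b\cdot e_1\in(\sqrt2,2].
\]
Let $b^\perp$ be a unit vector orthogonal to $b$ and to the $y$-axis.
Consider velocity fields that depend only on $b\cdot(x,y,z)$ and $y$. Their
part $v'$ orthogonal to $b^\perp$ solves the planar problem with Reynolds
number $R'$. Their $b^\perp$ component $w$ solves
\[
w_t+v'\cdot\nabla w=\Delta w+R\,(b^\perp\!\cdot e_1)\sin y .
\]

The homogeneous equation contracts functions of mean zero exponentially in
$L^2$. So every bounded full solution $v'$ determines a unique bounded full
solution $w$ of mean zero, with uniform bounds on all derivatives. The planar
invariant set is therefore a factor of a compact invariant set of the
three-dimensional equation, and the latter has positive entropy.

These solutions are $2\pi N$-periodic if
$p\in(n_*/N)\Z\times N^{-1}\Z$. For all large $N$, the set
$\mathcal O_{R'}$ contains such a point.
\end{proof}

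\section{Obtaining a Strange Attractor}

It remains to find three simultaneously neutral modes to which
Proposition~\ref{prop:triad} applies, while all other modes decay.

\begin{proof}[Proof of Theorem~\ref{thm:lorenz}]
Let $n$ be large and even, and put $\eps=(6n)^{-1/2}$. Write wave vectors and
the Reynolds number as
\[
p=(\eps\hat k,\eps^2\hat l),\qquad R^2=2(1+\eps^2\hat r).
\]
By Lemma~\ref{lem:small}, $\eps^{-4}\lambda(p)$ is analytic up to $\eps=0$
when $\hat k\ne0$. Its value at $\eps=0$ is
\[
\Lambda(\hat k,\hat l)=\hat r\hat k^2-3\hat k^4-9\hat l^2 .
\]
In these coordinates $e/n=(0,6)$. We take $(\hat k,\hat l,\hat r)$ near
$(1,\frac53,28)$, and put
\[
p_1=p,\qquad p_2=2p-e/n,\qquad p_3=p_1+p_2 .
\]

\smallskip
\emph{The spectrum.} At the central parameter value,
\[
p_1=(1,\tfrac53),\qquad p_2=(2,-\tfrac83),\qquad p_3=(3,-1),
\]
and $\Lambda$ vanishes at all three points. The Jacobian matrix of these
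three values with respect to $(\hat r,\hat k,\hat l)$ is
\[
\begin{pmatrix}1&44&-30\\4&32&96\\9&-468&54\end{pmatrix}.
\]
Its determinant is $139968\ne0$. Hence, for large $n$, there is a nearby
parameter value at which all three eigenvalues $\lambda(p_i)$ vanish. Near
that value they can be used as parameters.

At every other lattice point $(i,\frac53i-6j)$ with $i\ge1$ we have
$\Lambda<0$. Indeed, for $i=1,2,3$ the point $p_i$ is the unique one with the
smallest $|\hat l|$, and for $i\ge4$ we have $28i^2-3i^4<0$.

By (\ref{eq:nec}), a chain with $p_x\neq0$ and an eigenvalue in
$\Re\lambda\ge0$ must have $\kappa=O(\eps^2)$ and $\eta=O(\eps^2)$. Its
scaled wave vector therefore belongs to a fixed finite set, to which
Lemma~\ref{lem:small} applies. Chains with $p_x=0$ are stable. So $L$ has a
semisimple three-dimensional kernel, and the rest of its spectrum lies in the
open left half-plane.

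The center manifold theorem with parameters \cite[Chapter 2]{HI} now gives a
locally attracting three-dimensional invariant manifold, of any prescribed
finite smoothness, which respects the symmetries. The vectors $p_1,p_2$ form
a basis of the lattice, and $e=n(2p_1-p_2)$ with $n$ even. So translations by
half-periods preserve both the force and the symmetry class. They change the
signs of any two of the three amplitudes.

\smallskip
\emph{The quadratic coefficients.} Let $x_i$ be the amplitude of
$\phi^{p_i}$. By Lemma~\ref{lem:quad}, in scaled coordinates,
\[
\eps^{-5}C(q,r)\to(q\times r)(r_x^2-q_x^2)+2q_xr_xp_xp_y,\qquad p=q+r .
\]
The values we need are the following.
\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
$q$ & $r$ & $q+r$ & $\lim\eps^{-5}C(q,r)$\\ \hline
$p_3$ & $-p_2$ & $p_1$ & $-30-20=-50$\\
$p_3$ & $-p_1$ & $p_2$ & $48+32=80$\\
$p_1$ & $p_2$ & $p_3$ & $-18-12=-30$\\
$p_1$ & $p_1$ & $2p_1$ & $40/3$\\
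$2p_1$ & $-p_1$ & $p_1$ & $-20/3$\\ \hline
\end{tabular}
\end{center}
Up to factors $1+o(1)$, the quadratic terms of
$\dot x_1,\dot x_2,\dot x_3$ are therefore
\[
-50\,\eps^3x_2x_3,\qquad 20\,\eps^3x_1x_3,\qquad
-\tfrac{10}3\,\eps^3x_1x_2 .
\]

\smallskip
\emph{The cubic coefficient.} To second order, the mode $x_1$ excites the
chains of $2p_1$ and of $0$. Since $\Lambda(2p_1)=-36$, the slow mode at
$2p_1$ has amplitude
\[
\frac{\frac12\cdot\frac{40}3\cdot\frac14\,\eps^3}{36\,\eps^4}\,x_1^2
=\frac5{108\,\eps}\,x_1^2 ,
\]
up to a factor $1+o(1)$. It contributes
$(-\frac{25}{81}+o(1))\eps^2x_1^3$ to $\dot x_1$.

The other modes of these two chains decay at a rate of order one or more. By
(\ref{eq:Q}), their velocity norm is $O(\eps^2x_1^2)$. Since
$\|P_{p_1}D\|\le C\eps$, they contribute only $O(\eps^3)x_1^3$ to $\dot x_1$.
So the coefficient of $x_1^3$ is negative for large $n$.

Proposition~\ref{prop:triad} now applies with $(x,y,z)=(x_3,x_2,x_1)$.
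\end{proof}

\begin{thebibliography}{99}

\bibitem{ABS} V. Afraimovich, V. Bykov and L. Shilnikov, On attracting
structurally unstable limit sets of Lorenz attractor type,
{\em Trudy Moskov. Mat. Obshch.} {\bf 44} (1982), 150--212.

\bibitem{AM} V. Arnold and L. Meshalkin, A. N. Kolmogorov's seminar on
selected problems of analysis (1958/59), {\em Uspekhi Mat. Nauk} {\bf 15}
(1960), 247--250.

\bibitem{BBLV} J. B. van den Berg, M. Breden, J.-P. Lessard and L. van Veen,
Spontaneous periodic orbits in the Navier--Stokes flow,
{\em J. Nonlinear Sci.} {\bf 31} (2021), 41.

\bibitem{BW} K. Burns and H. Weiss, A geometric criterion for positive
topological entropy, {\em Comm. Math. Phys.} {\bf 172} (1995), 95--118.

\bibitem{CTZ} M. Capi\'nski, D. Turaev and P. Zgliczy\'nski, Computer
assisted proof of the existence of the Lorenz attractor in the
Shimizu--Morioka system, {\em Nonlinearity} {\bf 31} (2018), 5410--5440.

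\bibitem{DF} B. Dubrulle and U. Frisch, Eddy viscosity of parity-invariant
flow, {\em Phys. Rev. A} {\bf 43} (1991), 5355--5364.

\bibitem{GVF} S. Gama, M. Vergassola and U. Frisch, Negative eddy viscosity
in isotropically forced two-dimensional flow: linear and nonlinear dynamics,
{\em J. Fluid Mech.} {\bf 260} (1994), 95--126.

\bibitem{HI} M. Haragus and G. Iooss, {\em Local Bifurcations, Center
Manifolds, and Normal Forms in Infinite-Dimensional Dynamical Systems},
Springer, 2011.

\bibitem{KY} J. Kennedy and J. Yorke, Topological horseshoes,
{\em Trans. Amer. Math. Soc.} {\bf 353} (2001), 2513--2530.

\bibitem{MS} L. Meshalkin and Ya. Sinai, Investigation of the stability of a
stationary solution of a system of equations for the plane movement of an
incompressible viscous liquid, {\em J. Appl. Math. Mech.} {\bf 25} (1961),
1700--1705.

\bibitem{NSC} The Navier--Stokes equations are chaotic, preprint,
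arXiv:2612.09214 (2026).

\bibitem{Ne} A. Nepomnyashchii, On stability of secondary flows of a viscous
fluid in unbounded space, {\em J. Appl. Math. Mech.} {\bf 40} (1976),
836--841.

\bibitem{PSF} N. Platt, L. Sirovich and N. Fitzmaurice, An investigation of
chaotic Kolmogorov flows, {\em Phys. Fluids A} {\bf 3} (1991), 681--696.

\bibitem{Ru} A. Rucklidge, Chaos in a low-order model of magnetoconvection,
{\em Physica D} {\bf 62} (1993), 323--337.

\bibitem{Sch} G. Schneider, Cahn--Hilliard description of secondary flows of
a viscous incompressible fluid in an unbounded domain,
{\em Z. Angew. Math. Mech.} {\bf 79} (1999), 615--626.

\bibitem{SST} A. Shilnikov, L. Shilnikov and D. Turaev, Normal forms and
Lorenz attractors, {\em Int. J. Bifurcation and Chaos} {\bf 3} (1993),
1123--1139.

\bibitem{Si} G. Sivashinsky, Weak turbulence in periodic flows,
{\em Physica D} {\bf 17} (1985), 243--255.

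\bibitem{WZ1} D. Wilczak and P. Zgliczy\'nski, A geometric method for
infinite-dimensional chaos: symbolic dynamics for the Kuramoto--Sivashinsky
PDE on the line, {\em J. Diff. Eq.} {\bf 269} (2020), 8509--8548;
arXiv:1710.00329.

\bibitem{WZ2} D. Wilczak and P. Zgliczy\'nski, Symbolic dynamics for the
Kuramoto--Sivashinsky PDE on the line: connecting orbits between periodic
orbits, arXiv:2405.17087.

\bibitem{Y} V. Yudovich, Example of the generation of a secondary stationary
or periodic flow when there is loss of stability of the laminar flow of a
viscous incompressible fluid, {\em J. Appl. Math. Mech.} {\bf 29} (1965),
527--544.

\bibitem{ZM} P. Zgliczy\'nski and K. Mischaikow, Rigorous numerics for
partial differential equations: the Kuramoto--Sivashinsky equation,
{\em Found. Comput. Math.} {\bf 1} (2001), 255--288.

\end{thebibliography}
\end{document}
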